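\documentclass[12pt]{amsart}
\usepackage[top=35truemm,bottom=35truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Sign}{\operatorname{Sign}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Jac}{\operatorname{Jac}}

\title{Kodaira Fibrations of Genus Three and Signature Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The fiber genus of a Kodaira fibration is at least three, and its signature is a positive multiple of four. We construct a Kodaira fibration which attains both lower bounds. We also obtain signature four in fiber genera four and six. Finally, we show that a Kodaira fibration of genus four with a fiberwise automorphism has signature divisible by eight, unless its fibers cover the Bolza curve.
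\end{abstract}

\maketitle

\section*{Introduction}

Let $f\colon S\to B$ be a smooth morphism with connected fibers from a complex projective surface onto a smooth projective curve. Denote by $g$ the genus of a fiber, called the genus of $f$, and by $b$ the genus of $B$. One calls $f$ a {\em Kodaira fibration} if its fibers are not all isomorphic. Put $K_f=K_S-f^*K_B$ and $\chi_f=\deg f_*\mathcal{O}_S(K_f)$. The following facts are classical (see the survey \cite{cat}):
\begin{itemize}
\item $K_f^2=12\chi_f$, and the signature of $S$ is $\Sign(S)=4\chi_f$.
\item $f$ is a Kodaira fibration if and only if $\chi_f>0$.
\item A Kodaira fibration has $g\ge 3$.
\end{itemize}
Thus the smallest conceivable pair of invariants is $(g,\Sign(S))=(3,4)$.

For differentiable surface bundles this pair occurs, by Meyer \cite{meyer} (see also \cite{ekkos}). The holomorphic examples of Kodaira, Atiyah and Hirzebruch \cite{kod,ati,hir} are ramified coverings of products of curves, and their signatures are larger. Bryan and Donagi \cite{bd} reached signature $16$ by this method. Lee, L\"onne and Rollenske \cite{llr} investigated whether a smaller signature is possible, and to our knowledge $16$ is still the least value in the literature.

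In genus $3$ there is a further difficulty, since the fibers cannot be obtained from Kodaira's covering construction. Explicit complete curves in the coarse moduli space of genus $3$ curves were found by Zaal \cite{zaal} and, recently, by Grushevsky and Ritzenthaler \cite{gr}. In general such a curve carries a family only after a base change, which multiplies the signature by its degree.

Our main result is that both lower bounds are attained at once.

\begin{thm}\label{main}
There exists a Kodaira fibration of genus $3$ and signature $4$. Its base can be taken to have any genus $b\ge 11$. Consequently, the signatures of Kodaira fibrations of genus $3$ are exactly the positive multiples of $4$.
\end{thm}

The method also gives examples whose fibers are ramified coverings of a fixed curve.

\begin{thm}\label{even}
There exist Kodaira fibrations of signature $4$ in the following two cases.

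\smallskip
\noindent
$(1)$ $g=6$ and any $b\ge 6$. The fibers are double coverings of the Fermat quartic.

\smallskip
\noindent
$(2)$ $g=4$ and any $b\ge 7$. The fibers are double coverings of the Bolza curve $v^2=u^5-u$.
\end{thm}

\noindent
We do not claim that these base genera are minimal, and we do not treat other fiber genera. The third result shows that the curve in (2) is forced.

\begin{thm}\label{cong}
Let $f\colon S\to B$ be a Kodaira fibration of genus $4$, and let $\sigma$ be an automorphism of $S$ of prime order with $f\circ\sigma=f$. If $\Sign(S)$ is not divisible by $8$, then $\sigma$ is an involution and the quotient of every fiber by $\sigma$ is the Bolza curve.
\end{thm}

We outline the construction. Consider double coverings of a fixed curve $F$ branched at two moving points. They were used by Gonz\'alez D\'iez and Harvey \cite{gdh} when $F$ has genus $2$. When $F$ has genus $3$, passing to their Prym varieties is Zaal's idea. As usual, the two points are kept apart by means of the difference map to the Jacobian (cf.\ \cite{cgo}).

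To make the signature small, we choose the parameter curve directly in the space of double coverings, by a divisor of low degree invariant under a group of automorphisms of $F$, and we divide by this group. (Symmetry is used in \cite{gr} to lower the genus of a complete curve.) For the Fermat quartic and the Bolza curve, the Hodge class has degree $1/2$ on the quotient. The essential point is that a single base change of degree $2$ then removes all singular fibers, both for the double coverings and for the genus $3$ curves whose Jacobians are the Prym varieties.

\section{Double coverings branched at two points}

We work over $\mathbb{C}$. Let $F$ be a smooth projective curve of genus $h\ge2$. Put $J=\Pic^0(F)$, and let $\Theta$ be a symmetric theta divisor on $J$.

\begin{lem}\label{inv}
Let $p\colon W\to B$ be a holomorphic fiber bundle with fiber $F$. Let $R\subset W$ be a curve, \'etale of degree $2$ over $B$, such that $R\sim 2\mathfrak{d}$ for some $\mathfrak{d}\in\Pic(W)$. Then the associated double covering $S\to W$ gives a smooth fibration $f\colon S\to B$ of genus $2h$ with
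$$
\chi_f=-R^2/8 .
$$
\end{lem}

\begin{proof}
The bundle $p$ becomes trivial after a finite \'etale base change, so $K_p^2=0$. Adjunction gives $K_pR=-R^2$. Hence $12\chi_f=K_f^2=2(K_p+R/2)^2=-3R^2/2$.
\end{proof}

Put
$$
\overline{V}=\{(x,y,\beta)\in F\times F\times J \mid 2\beta=x-y\},
$$
and let $V\subset\overline{V}$ be the open set where $x\ne y$, or equivalently where $\beta\notin J[2]$. We also write $x$, $y$, $\beta$ for the three projections. The difference map $\delta\colon F\times F\to J$ is surjective on first homology. Therefore $\overline{V}$ is a connected \'etale covering of $F\times F$ of degree $2^{2h}$.

A point of $V$ determines the class $y+\beta\in\Pic^1(F)$, whose double is $x+y$. Thus it determines a double covering of $F$ branched at $x$ and $y$.

We recall the standard formula
\begin{equation}\label{delta}
\delta^*\mathcal{O}_J(2\Theta)\simeq (K_F\boxtimes K_F)(2\Delta),
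\end{equation}
where $\Delta$ is the diagonal (see \cite{wel}). It gives $(\delta^*\Theta)^2=2h(h-1)$. The pull-back of $\delta^*\Theta$ to $\overline{V}$ is numerically equivalent to $4\beta^*\Theta$, so
\begin{equation}\label{square}
(\beta^*\Theta)^2=2^{2h-3}h(h-1).
\end{equation}
This number is $4$ for $h=2$ and $48$ for $h=3$.

\begin{lem}\label{degree}
Let $T$ be a smooth projective curve, possibly disconnected, with a morphism to $V$. Let $d$ be the degree of $\beta^*\Theta$ on $T$, and let $\Gamma_x,\Gamma_y\subset F\times T$ be the graphs of $x$ and $y$. Then
$$
(\Gamma_x+\Gamma_y)^2=-8d,\qquad \deg (K_{\overline V}|_T)=8d .
$$
Moreover, $d>0$ if the morphism is non-constant on some component.
\end{lem}

\begin{proof}
The image of $T$ in $F\times F$ misses $\Delta$. So \eqref{delta} gives
$$
8d=(2h-2)(\deg x+\deg y).
$$
The right hand side is the degree of $K_{\overline V}$ on $T$. The two graphs are disjoint, and their self-intersection numbers are $-(2h-2)\deg x$ and $-(2h-2)\deg y$. All assertions follow.
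\end{proof}

\section{Division by a group of automorphisms}

Let $G$ be a subgroup of $\Aut(F)$. It acts diagonally on $\overline V$ and commutes with the involution
$$
s(x,y,\beta)=(y,x,-\beta).
$$
Put $\widehat G=G\times\langle s\rangle$. We let $s$ act trivially on $F$ and on $\Pic^1(F)$, and as $-1$ on $J$. Since $y+\beta=x-\beta$, both $\beta\colon\overline V\to J$ and $y+\beta\colon \overline V\to\Pic^1(F)$ are $\widehat G$-equivariant.

Let $\Sigma$ be the set of points of $V$ fixed by some non-trivial element of $G$. It is a finite set. The stabilizer in $\widehat G$ of a point $(x,y,\beta)\in V\setminus\Sigma$ meets $G$ trivially. Hence it is either trivial or of the form
\begin{equation}\label{stab}
\{1,(\gamma,s)\},\quad\text{where $\gamma\in G$ is an involution exchanging $x$ and $y$.}
\end{equation}

\begin{defn}\label{adm}
A linear system $\Lambda\subset|k\Theta|$ is {\em admissible} for $G$ if the following hold.

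\smallskip
\noindent
(i) Every member of $\Lambda$ is $\widehat G$-invariant.

\smallskip
\noindent
(ii) The base locus of $\Lambda$ is disjoint from $J[2]\cup\beta(\Sigma)$.

\smallskip
\noindent
(iii) The pull-back of $\Lambda$ to $\overline V$ has positive dimension.

\smallskip
\noindent
(iv) $k(\beta^*\Theta)^2=|G|$.
\end{defn}

For the rest of this section, we assume that an admissible system $\Lambda$ is given and that {\em every involution in $G$ has a fixed point on $F$}.

Take a general member $Z\in\Lambda$. By (ii), $\beta^*Z$ is a divisor on $\overline V$ supported in $V\setminus\Sigma$. By (iii), one of its components contains a point with trivial stabilizer in $\widehat G$. Let $T$ be the normalization of the union of the $\widehat G$-translates of this component, and put
$$
C=T/\widehat G .
$$
Then $C$ is a connected smooth projective curve. The map $T\to C$ has degree $2|G|$, and its ramification indices are at most $2$ by \eqref{stab}. Denote its branch locus by $D\subset C$. Since $\beta^*\Theta$ is nef, Lemma~\ref{degree} and (iv) show that the degree $d$ of $\beta^*\Theta$ on $T$ satisfies
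\begin{equation}\label{dbound}
0<d\le|G| .
\end{equation}

We first construct a double covering over the function field $K=\mathbb{C}(C)$. The generic fiber $F_K$ of $(F\times T)/\widehat G\to C$ is a twist of $F$. The invariant divisor $\Gamma_x+\Gamma_y$ descends to a divisor $R_K$ of degree $2$ on $F_K$. The equivariant morphism $y+\beta\colon T\to\Pic^1(F)$ descends to a $K$-point of the Picard scheme of $F_K$, whose double is the class of $R_K$. The Brauer group of $K$ vanishes by Tsen's theorem, so this point is represented by a divisor $A_K$ on $F_K$. We fix a rational function $\varphi$ on $F_K$ with
\begin{equation}\label{phi}
\operatorname{div}(\varphi)=R_K-2A_K ,
\end{equation}
and denote by $\widetilde F_K\to F_K$ the double covering given by $\sqrt\varphi$.

\begin{prop}\label{descent}
Let $B\to C$ be any connected double covering whose branch locus contains $D$.

\smallskip
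\noindent
$(1)$ The pull-back of $\widetilde F_K$ to $B$ has good reduction at every ramification point of $B\to C$.

\smallskip
\noindent
$(2)$ There is a Kodaira fibration $f\colon S\to B$ as in Lemma~$\ref{inv}$ with $\chi_f=1$. Its generic fiber is a quadratic twist, by the covering involution, of the pull-back of $\widetilde F_K$.
\end{prop}

\begin{proof}
Let $T'$ be the normalization of $T\times_CB$. The ramification indices of $T\to C$ are at most $2$, and $B\to C$ is ramified over $D$. Hence $T'\to B$ is an \'etale $\widehat G$-torsor. Put
$$
W=(F\times T')/\widehat G .
$$
Then $p\colon W\to B$ is a fiber bundle with fiber $F$. The sum of the two graphs in $F\times T'$ descends to a curve $R\subset W$, \'etale of degree $2$ over $B$. As $T'\to T$ has degree $2$, Lemma~\ref{degree} gives
\begin{equation}\label{Rsq}
R^2=\frac{-8\cdot 2d}{2|G|}=-\frac{8d}{|G|}.
\end{equation}

Let $\tau$ be the involution of $B$ over $C$. It acts on $T'$ over $T$ and commutes with $\widehat G$. Letting it act trivially on $F$, we obtain an involution of $W$ which preserves $R$. Regard $\varphi$ as a $\tau$-invariant function on $W$. By \eqref{phi},
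$$
\operatorname{div}(\varphi)=R-2A+\sum_{q\in B}n_qW_q ,
$$
where $A$ is a $\tau$-invariant divisor without vertical components and $W_q=p^{-1}(q)$. We have $n_{\tau(q)}=n_q$.

We claim that $n_q$ is even if $\tau(q)=q$. Take $t'\in T'$ over $q$, with image $t\in T$. Then $\tau(t')=\alpha(t')$ for some $\alpha\in\widehat G$, and $\alpha$ fixes $t$. Under the identification $W_q\simeq F$ given by $t'$, the involution $\tau$ acts as $\alpha^{-1}$. By \eqref{stab}, this is either the identity or an involution in $G$ which exchanges the two points of $R\cap W_q$. In both cases $\tau$ has a fixed point $w\in W_q\setminus R$.

Near $w$, write
$$
\varphi=\varepsilon\, a^{-2}z^{n_q}.
$$
Here $\varepsilon$ is a unit, $a$ is a local meromorphic equation of $A$, and $z$ is a coordinate on $B$ at $q$ with $\tau^*z=-z$. We have $\tau^*a=ca$ for a unit $c$ with $c\cdot\tau^*c=1$, so that $c(w)^2=1$. Evaluating
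$$
1=\frac{\tau^*\varphi}{\varphi}=\frac{\tau^*\varepsilon}{\varepsilon}\,c^{-2}(-1)^{n_q}
$$
at $w$ proves the claim.

The normalization of $W$ in $\mathbb{C}(W)(\sqrt\varphi)$ is branched along $R$ and along the fibers $W_q$ with $n_q$ odd. So the claim implies (1).

The claim also shows that $\sum n_qq$ has even degree. Hence this divisor is linearly equivalent to $2M$ for some divisor $M$ on $B$, and $R\sim2(A-p^*M)$. Lemma~\ref{inv} now gives a smooth fibration $f\colon S\to B$. Its function field is obtained by adjoining the square root of the product of $\varphi$ and a function on $B$. By \eqref{Rsq}, we have $\chi_f=d/|G|$. This is an integer, so it equals $1$ by \eqref{dbound}.
\end{proof}

\begin{lem}\label{base}
Let $D'\subset C$ be the union of $D$ and at most $m$ further points. If $2b-2\ge 8+k+m$, then there is a connected double covering $B\to C$ of genus $b$ whose branch locus contains $D'$.
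\end{lem}

\begin{proof}
We have just seen that $d=|G|=\beta^*\Theta\cdot\beta^*Z$. By Lemma~\ref{degree}, $\beta^*\Theta$ is positive on every component of $\beta^*Z$. Hence $\beta^*Z$ is reduced and $T$ is its normalization. The Hurwitz formula, adjunction and Lemma~\ref{degree} give
$$
|G|\,(4g(C)-4+\#D)=\deg K_T\le (K_{\overline V}+\beta^*Z)\,\beta^*Z=(8+k)|G| .
$$
Thus the even number $N=2b-2-(4g(C)-4)$ is at least $\#D'$. Take a double covering branched at $N$ points including those of $D'$. If $N=0$, then $g(C)\ge2$, and we take a connected \'etale one.
\end{proof}

The following remark will be used to find admissible systems. The line bundle $\mathcal{O}_J(2\Theta)$ does not depend on the choice of the symmetric theta divisor, so it is invariant under $\widehat G$. We linearize it so that $\widehat G$ acts trivially on its fiber at the origin. Then $\widehat G$ acts on the $2^h$-dimensional space $H^0(J,2\Theta)$. All second order theta functions are even, so $-1$ acts trivially on this space. For these facts, and for the Kummer map used in \S4, see \cite[Chapter 4]{bl}.

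\section{The Fermat quartic and fibrations of genus three}

In this section, $F\subset\mathbb{P}^2$ is the curve defined by $\Phi=X_0^4+X_1^4+X_2^4$. Let $G$ be the group of order $96$ induced by the monomial matrices whose non-zero entries are fourth roots of unity. Since $F$ is not hyperelliptic, $\delta$ is injective outside $\Delta$. We denote the image of $\delta$ by $F-F$.

\begin{lem}\label{pencil}
There are $\widehat G$-invariant sections $\vartheta_0,\vartheta_1\in H^0(J,2\Theta)$ such that $\vartheta_0(0)\neq0$ and $\operatorname{div}(\vartheta_1)=F-F$.
\end{lem}

\begin{proof}
Evaluation at the origin is a non-zero invariant linear form on $H^0(J,2\Theta)$. So $\vartheta_0$ is obtained by averaging.

The existence of a section with divisor $F-F$ is classical \cite{gg,wel}. We recall the argument, because we need its leading term. For an even function of three variables, vanishing to order $4$ at the origin imposes $7$ conditions. Hence some $\vartheta_1\ne0$ vanishes to order at least $4$. By \eqref{delta}, $\delta^*\vartheta_1$ gives a section of $(K_F\boxtimes K_F)(-2\Delta)$.

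Any such section is zero. Indeed, view it in $H^0(K_F)^{\otimes2}$. Its symmetric part is a quadric containing $F$, hence zero. Its alternating part is decomposable, since $h=3$, and has zero Wronskian, so it is zero too. Therefore $\operatorname{div}(\vartheta_1)$ contains $F-F$. Both divisors have intersection number $12$ with $\Theta^2$, so they are equal.

The map $\delta$ is birational onto $F-F$, and its scheme-theoretic fiber over $0$ is $\Delta$. Hence $F-F$ has multiplicity $-\Delta^2=4$ at the origin, and its projectivized tangent cone contains the canonical curve. So the leading term of $\vartheta_1$ is a non-zero multiple of $\Phi\in\operatorname{Sym}^4H^0(K_F)$.

A matrix $U$ preserving $\Phi$ acts on $H^0(K_F)$ as $\det U$ times its action on linear forms. For our matrices $(\det U)^4=1$, so the leading term is $G$-invariant. As $F-F$ is $G$-invariant, $G$ acts on $\vartheta_1$ by a character, and we have just shown that this character is trivial.
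\end{proof}

We need the fixed points of the elements of prime order in $G$.

An involution fixes a line in $\mathbb{P}^2$ pointwise, its axis. It acts non-trivially on the tangent line of $F$ at each fixed point, so the axis meets $F$ transversally at four points. These are all the fixed points on $F$, by the Hurwitz formula and because $F$ is not hyperelliptic. In particular, $G$ satisfies the assumption on involutions made in \S2.

A subgroup of order $3$ is conjugate to the group of cyclic permutations of the coordinates. The fixed points of the latter on $F$ are $(1:\omega:\omega^2)$ and $(1:\omega^2:\omega)$, where $\omega$ is a primitive cube root of unity. They are the points of contact of the bitangent $X_0+X_1+X_2=0$.

\begin{lem}\label{avoid}
We have $(F-F)\cap J[2]=\{0\}$ and $(F-F)\cap\beta(\Sigma)=\emptyset$.
\end{lem}

\begin{proof}
The first assertion holds because $2u\sim2v$ implies $u=v$ on a non-hyperelliptic curve.

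Suppose that $\gamma\in G$ has prime order and fixes $(x,y,\beta)\in V$, and that $\beta=u-v$ with $u,v\in F$. Then $u\ne v$, and $\gamma$ fixes $u$ and $v$ by the injectivity of $\delta$. The relation $2\beta=x-y$ reads
$$
2u+y\sim2v+x .
$$
These two divisors are distinct. By the Riemann--Roch theorem, there is a unique point $z\in F$ such that $2u+y+z$ and $2v+x+z$ are line sections. By uniqueness, $\gamma$ fixes $z$.

If $\gamma$ is an involution, the tangent line at $u$ meets the axis only at $u$. So $z=u$. In the same way $z=v$, a contradiction.

If $\gamma$ has order $3$, then both line sections equal $2u+2v$. The first gives $z=v$ and the second gives $z=u$, again a contradiction.
\end{proof}

\begin{prop}\label{fermat}
The pencil spanned by $\vartheta_0$ and $\vartheta_1$ is admissible for $G$, with $k=2$.
\end{prop}

\begin{proof}
Condition (i) follows from Lemma~\ref{pencil}. The base locus lies in $(F-F)\setminus\{0\}$, so (ii) follows from Lemma~\ref{avoid}.

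The image $\beta(\overline V)$ contains $J[2]$. The section $\vartheta_1$ vanishes at the origin, but at no other point of $J[2]$, while $\vartheta_0(0)\ne0$. Hence $\beta^*\vartheta_0$ and $\beta^*\vartheta_1$ are linearly independent, which is (iii).

Finally, $2(\beta^*\Theta)^2=96=|G|$ by \eqref{square}.
\end{proof}

Proposition~\ref{descent} and Lemma~\ref{base} with $m=0$ now prove Theorem~\ref{even}~(1).

We pass to genus $3$. Let $\widetilde F\to F$ be a double covering branched at two points. Its Prym variety $P\subset\Jac(\widetilde F)$ has dimension $3$. By \cite{mum}, the theta divisor of $\Jac(\widetilde F)$ restricts to twice a principal polarization $\Xi$ on $P$.

\begin{lem}[cf.\ \cite{zaal}]\label{indec}
The principally polarized abelian variety $(P,\Xi)$ is indecomposable.
\end{lem}

\begin{proof}
Otherwise $P$ contains an elliptic curve $E$ with $\Xi\cdot E=1$. Then $E$ has degree $2$ with respect to the theta divisor of $\Jac(\widetilde F)$. Composing the Abel--Jacobi map with the dual of the inclusion of $E$, we get a morphism $\pi\colon\widetilde F\to E$ of degree $2$.

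The covering involution $\sigma$ of $\widetilde F\to F$ acts as $-1$ on $E$. So $\pi\circ\sigma=e-\pi$ for some $e\in E$. Hence $\pi$ induces a morphism of degree $2$ from $F$ to the quotient of $E$ by $z\mapsto e-z$, which is $\mathbb{P}^1$. This is impossible, since $F$ is not hyperelliptic.
\end{proof}

We use two published results.

\smallskip
\noindent
(A) (Oort--Ueno \cite{ou}, Serre \cite[Appendix]{ser}) A geometrically indecomposable principally polarized abelian threefold over a field $K$ of characteristic zero is a quadratic twist of the Jacobian of a smooth genus $3$ curve over $K$.

\smallskip
\noindent
(B) (Deligne--Mumford \cite[Theorem 2.4]{dm}) A curve of genus at least $2$ over a discretely valued field has stable reduction if its Jacobian has semistable reduction.

\smallskip

In the situation of (B), if the Jacobian has good reduction, then the stable fiber is of compact type. Recall also that an abelian variety over $\mathbb{C}(B)$ has good reduction at a point if its local monodromy there is trivial.

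\begin{proof}[Proof of Theorem~\ref{main}]
We apply \S2 to the pencil of Proposition~\ref{fermat}. Let $P_K$ be the Prym variety of $\widetilde F_K\to F_K$. For $c\in C$, let $M_c$ be the local monodromy at $c$ on its first cohomology. Applying Proposition~\ref{descent}~(1) to a double covering branched over $c$, we get
$$
M_c^2=1\quad\text{for every } c\in C.
$$

By Lemma~\ref{indec} and (A), there is a smooth genus $3$ curve $X_K$ over $K$ whose Jacobian is a quadratic twist of $P_K$. The local monodromy of $\Jac(X_K)$ at $c$ is $\pm M_c$, so its square is the identity as well. Let $D'$ be the union of $D$ and the finitely many points at which this monodromy is non-trivial.

Take any connected double covering $B\to C$ whose branch locus contains $D'$. The pull-back of $\Jac(X_K)$ to $B$ has good reduction everywhere. By (B), the pull-back of $X_K$ extends to a family $f'\colon X\to B$ of stable curves of compact type.

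Let $S\to W\to B$ be given by Proposition~\ref{descent}~(2), and let $\mathcal{P}\to B$ be its relative Prym variety. The principally polarized abelian schemes $\mathcal{P}$ and $\Pic^0(X/B)$ have isomorphic geometric generic fibers. Hence they become isomorphic after a finite base change.

By Lemma~\ref{indec}, every fiber of $f'$ therefore has an indecomposable Jacobian. A singular stable curve of compact type has a decomposable Jacobian, so $f'$ is smooth. Moreover, the two Hodge bundles have the same degree. That of $\mathcal{P}$ is the anti-invariant part of $f_*\mathcal{O}_S(K_f)$. The invariant part is $p_*\mathcal{O}_W(K_p)$, which has degree $0$. Thus
$$
\chi_{f'}=\chi_f=1 ,
$$
and $f'$ is a Kodaira fibration of genus $3$ with $\Sign(X)=4$.

Next we bound the base genus. Let $c\in D'\setminus D$. Applying Proposition~\ref{descent}~(2) to a double covering unramified over $c$, we see that $M_c=\pm1$. So the local monodromy of $\Jac(X_K)$ at $c$ is $-1$. Consequently, the involution of $B$ induces on the fiber of $f'$ over $c$ an automorphism acting as $-1$ on $H^1$. This fiber is hyperelliptic.

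The hyperelliptic locus is affine, so the general fiber of $f'$ is not hyperelliptic. On the moduli stack of smooth genus $3$ curves, the class of the hyperelliptic divisor is $9$ times the Hodge class \cite[\S3.H]{hm}. Hence $f'$ has at most $9$ hyperelliptic fibers, and $\#(D'\setminus D)\le9$. The set $D'$ does not depend on $B$. So Lemma~\ref{base}, with $k=2$ and $m=9$, allows us to choose $B$ of any genus $b\ge11$.

Finally, a connected \'etale base change of degree $n$ gives signature $4n$.
\end{proof}

\section{The Bolza curve and fibrations of genus four}

For a curve $F$ of genus $2$, we denote the hyperelliptic involution by $\iota$. Let first $F$ be the Bolza curve $v^2=u^5-u$, and let $G$ be generated by
$$
\rho(u,v)=(iu,\ e^{\pi i/4}v),\qquad \eta(u,v)=(1/u,\ iv/u^3).
$$
Then $\rho^4=\iota$, and $G/\langle\iota\rangle$ is the dihedral group of order $8$. So $|G|=16$. By the Hurwitz formula, every involution of a genus $2$ curve has a fixed point.

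\begin{prop}\label{bolza}
The $\widehat G$-invariant sections of $\mathcal{O}_J(4\Theta)$ have no common zero. They define an admissible linear system for $G$, with $k=4$.
\end{prop}

\begin{proof}
The action of $\widehat G$ on the $4$-dimensional space $H^0(J,2\Theta)$ factors through $G/\langle\iota\rangle$. Decompose this space into irreducible representations. The trivial representation occurs, by evaluation at the origin. So there is at most one summand of dimension $2$.

If $z$ spans a summand of dimension $1$, then $z^2$ is invariant. A summand of dimension $2$ has a basis $z_+,z_-$ which is exchanged by $\eta$ and satisfies $\rho z_\pm=\pm iz_\pm$. Then $z_+z_-$ is invariant.

Suppose that all these invariant sections vanish at $\beta\in J$. Since $|2\Theta|$ has no base point, the summand of dimension $2$ occurs, and exactly one of $z_+,z_-$ is non-zero at $\beta$. So the image of $\beta$ under the Kummer map $J\to\mathbb{P}^3$ is fixed by $\rho$ but not by $\eta$. The fibers of this map are the sets $\{\pm\beta\}$, hence
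$$
\rho\beta=\pm\beta,\qquad \eta\beta\ne\pm\beta .
$$
The first relation gives $-\beta=\rho^4\beta=\beta$. Thus $\beta$ is a non-zero $2$-torsion point fixed by $\rho$.

The non-zero $2$-torsion points correspond bijectively to the unordered pairs of branch points $0,\infty,\pm1,\pm i$. The only pair preserved by $u\mapsto iu$ is $\{0,\infty\}$, and it is also preserved by $\eta$. This contradiction proves the first assertion.

Conditions (i), (ii) and (iii) of Definition~\ref{adm} follow at once, and $4(\beta^*\Theta)^2=16=|G|$ by \eqref{square}.
\end{proof}

Proposition~\ref{descent} and Lemma~\ref{base} with $m=0$ now prove Theorem~\ref{even}~(2).

It remains to show that no other curve of genus $2$ can be used.

\begin{lem}\label{orbit}
If a curve $F$ of genus $2$ is not the Bolza curve, then $\Aut(F)$ has an orbit of odd cardinality on the set of theta characteristics of $F$.
\end{lem}

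\begin{proof}
The theta characteristics correspond to the six branch points in $\mathbb{P}^1$ and to the ten partitions of these points into two triples. It suffices to show that a Sylow $2$-subgroup $H$ of $\Aut(F)/\langle\iota\rangle\subset\mathrm{PGL}_2(\mathbb{C})$ fixes one of them. We may assume that $H$ fixes no branch point. Then its orbits on the branch points have sizes $(2,2,2)$ or $(2,4)$.

If $H$ is cyclic, these orbits are free, so $|H|=2$. Choosing one point in each orbit gives an invariant partition.

Otherwise $H$ is dihedral of order $2n$ with $n\ge2$, and its non-free orbits on $\mathbb{P}^1$ have sizes $2,n,n$. If $n\ge4$, or if the sizes are $(2,2,2)$, the branch points are $0,\infty,\pm1,\pm i$ in a suitable coordinate. This gives the Bolza curve. In the remaining case, we may assume that $H$ consists of the maps $u\mapsto\pm u^{\pm1}$ and that the branch points are $0,\infty,\pm a,\pm1/a$. Then the partition into $\{0,a,-a\}$ and $\{\infty,1/a,-1/a\}$ is invariant.
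\end{proof}

\begin{proof}[Proof of Theorem~\ref{cong}]
Let $n$ be the order of $\sigma$. The quotient $W=S/\langle\sigma\rangle$ is smooth over $B$, say of genus $h$. The branch curve $R$ is \'etale over $B$, say of degree $r$. The moduli spaces of pointed smooth curves of genus $0$ and $1$ are affine. So $h\le1$ would force all fibers of $f$ to be isomorphic.

The Hurwitz formula now gives $h=2$ and $(n,r)=(2,2)$ or $(3,0)$. The moduli space of genus $2$ curves is affine, so $W\to B$ is a fiber bundle, with fiber $F$ say. Since $f$ is a Kodaira fibration, $r\ne0$. Thus $n=2$, and we are in the situation of Lemma~\ref{inv}.

Take a connected \'etale Galois covering $T\to B$, with group $\Gamma\subset\Aut(F)\times\langle s\rangle$, which trivializes $W$ and splits $R$ into the graphs of two maps $x,y\colon T\to F$. Subtracting $y$ from the restriction of $\mathfrak{d}$ to the fibers, we obtain an equivariant morphism $(x,y,\beta)\colon T\to V$. By Lemmas~\ref{inv} and~\ref{degree}, the degree of $\beta^*\Theta$ on $T$ is $|\Gamma|\chi_f$.

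Since $h=2$, the map $\beta\colon V\to J\setminus J[2]$ is the quotient by the involution
$$
(x,y,\beta)\mapsto(\iota y,\iota x,\beta).
$$
Its ramification locus is given by $y=\iota x$. Its branch locus is the union of the sixteen symmetric theta divisors $\Theta_\kappa=\{\kappa-z\mid z\in F\}$, where $\kappa$ runs over the theta characteristics. So the pull-back of each $\Theta_\kappa$ to $V$ is twice a divisor. The image of $T$ is not contained in the ramification locus: otherwise $x$ would be non-constant, and we would have $x=y$ wherever $x$ is a Weierstrass point.

Suppose that $F$ is not the Bolza curve, and let $O$ be an orbit as in Lemma~\ref{orbit}. The pull-back of $\sum_{\kappa\in O}\Theta_\kappa$ to $T$ has the form $2E$ for a $\Gamma$-invariant divisor $E$. As $\Gamma$ acts freely on $T$, its order divides $\deg E$. Hence
$$
\#O\cdot|\Gamma|\,\chi_f=2\deg E\in2|\Gamma|\,\mathbb{Z}.
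$$
Since $\#O$ is odd, $\chi_f$ is even, and $\Sign(S)$ is divisible by $8$.
\end{proof}

\end{document}
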